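\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[The maximal hyperbolic cross multiplier]{$L^p$ boundedness of the maximal hyperbolic cross multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal operator generated by the dilates of a smooth hyperbolic cross multiplier $m(\xi_1\xi_2)$ is bounded on $L^p(\R^2)$ for $1<p<\infty$. This answers a question of Dappa and Trebels, and of Seeger and Wright. The proof rests on a maximal inequality for two-parameter dyadic martingales, summed in any order compatible with the product order. We also obtain almost everywhere convergence of hyperbolic Riesz means of every positive order on $L^2$, and of step hyperbolic partial sums of double Fourier and Haar series on $L^p$, $p>1$.
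\end{abstract}
\maketitle

\section{Introduction}
Let $m\in C^3(\R)$ have compact support and let $\beta>0$. For $t>0$ the hyperbolic cross multiplier operator $\T_t$ on $\R^2$ is given by
$$\widehat{\T_tf}(\xi)=m\big(t|\xi_1||\xi_2|^\beta\big)\widehat f(\xi).$$
By the Marcinkiewicz multiplier theorem these operators are uniformly bounded on $L^p(\R^2)$, $1<p<\infty$. The less regular hyperbolic Riesz means, with multiplier $(1-\xi_1^2\xi_2^2)_+^\gamma$, were studied by El Kohen \cite{E} and Carbery \cite{C}. For the role of hyperbolic crosses in approximation theory see \cite{DTU}.

Our concern is the maximal function $\sup_{t>0}|\T_tf|$. When $m(0)\neq0$ the kernel of $\T_t$ is not integrable, so the usual domination by averages is not available. Whether this maximal operator is bounded on any $L^p$ was asked by Dappa and Trebels \cite{DT} in 1985, and again by Seeger and Wright \cite{SW}.

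The general theory does not decide the question. The dilates of a single Mikhlin--H\"ormander multiplier can generate an unbounded maximal operator \cite{CGHS}. For $N$ Marcinkiewicz multipliers in the plane Honz\'{\i}k \cite{H} proved the bound $O(\log N)$ and showed that it is sharp in that class; see also \cite{GHS}. If the hyperbolas are replaced by lines through the origin, which corresponds to $\beta=-1$, one meets the counterexample of Karagulyan \cite{K}. The closest positive result is due to Saari and Thiele \cite[Theorem 1.1]{ST}:

{\it Let $1<p<\infty$ and let $V:\R^2\to[0,\infty)$ be $1$-Lipschitz in the first variable. If $\widehat f$ is supported in $\{|\xi_2|\le1\}$, then the function $x\mapsto\T_{V(x)}f(x)$ has $L^p$ norm at most $C\|f\|_p$.}

We show that no assumption on $V$ or on $\widehat f$ is needed.

\begin{Theorem}\label{main}
If $1<p<\infty$, then there is a constant $C=C(p,\beta,m)$ such that for all Schwartz functions $f$,
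$$\Big\|\sup_{t>0}|\T_tf|\Big\|_{L^p(\R^2)}\le C\|f\|_{L^p(\R^2)}.$$
\end{Theorem}

Treating the four quadrants separately gives the same bound for the multipliers $m(t\xi_1\xi_2)$.

Theorem \ref{main} comes from an inequality for martingales. Let $x_1,\dots,x_N$ and $y_1,\dots,y_N$ be independent symmetric signs, and let $\F_{j,k}$ be generated by $x_1,\dots,x_j,y_1,\dots,y_k$. Put $Q=\{0,\dots,N-1\}^2$. An {\em array} is a family $c=(c_i)_{i\in Q}$ of real random variables with $c_i$ measurable for $\F_i$. For $E\subset Q$ write
$$S(E)=\sum_{(j,k)\in E}c_{j,k}\,x_{j+1}y_{k+1},\qquad \mu(E)=\sum_{i\in E}c_i^2 .$$
An {\em enumeration} is a bijection $n:Q\to\{0,\dots,N^2-1\}$ which is increasing in each coordinate. We put $L_t=\{i:n(i)<t\}$ and $S^*=\max_t|S(L_t)|$.

\begin{Theorem}\label{mart}
For $0<p<\infty$ there is a constant $C_p$, independent of $N$, the array and the enumeration, such that $\|S^*\|_p\le C_p\|\mu(Q)^{1/2}\|_p$.
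\end{Theorem}

The sequence $S(L_t)$ is in general not a martingale, because both signs in a new term may already have influenced earlier terms. Our proof counts its jumps. We assume a bound for their number with some constant $K$, and use it to control the size of certain families of stopping times. These families enter only through union bounds, so we recover the same bound with constant $CK^{1/2}$. This forces $K$ to be bounded independently of $N$.

\section{Notation and Preliminaries}
Intervals of indices are intervals of integers, and $[a,b)$ is empty if $b\le a$. The site $i=(j,k)$ lies in {\em column} $j$ and {\em row} $k$, and has {\em time} $n(i)$. We write $V[a,b)$, $H[a,b)$ and $T[a,b)$ for the sets of sites whose column, row or time, respectively, lies in $[a,b)$. These are the vertical, horizontal and time {\em strips}. A {\em box} is an intersection of strips. We put $U(j,k)=[j,N)\times[k,N)$ and
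$$\|E\|=\max\{|S(E\cap B)|:B\text{ is a box}\}.$$
We call this the norm of $E$. It is subadditive on disjoint sets, and $\|E\cap B\|\le\|E\|$ for every box $B$. Let $\NN(\lambda)$ be the largest number of disjoint strips of one kind, each of norm greater than $\lambda$.

The vertical {\em $\lambda$-net} of a box $E$ is the sequence $p_0=0<p_1<\cdots$, where $p_{l+1}$ is the least $p$ with $\|E\cap V[p_l,p)\|>\lambda$. It has at most $\NN(\lambda)+1$ points. If none of them lies in $(p,p']$, then $\|E\cap V[p,p')\|\le\lambda$. Horizontal and time nets are defined in the same way.

Put $\X_j=\F_{j,N}$ and $\Y_k=\F_{N,k}$. The letter $\tau$ always denotes a stopping time for $(\X_j)$ and $\sigma$ a stopping time for $(\Y_k)$, with values in $[0,N]$. The fields $\X_j$ and $\Y_k$ are conditionally independent given $\F_{j,k}$. In particular $\E(g|\Y_k)$ is $\F_{j,k}$-measurable whenever $g$ is $\X_j$-measurable. Every statement below has a {\em transpose}, obtained by exchanging rows with columns and $x$ with $y$. We use transposes freely.

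We need three known inequalities. First, Doob's inequality in each variable, and its dual, give for $1\le q<\infty$ and $g_i\ge0$,
\begin{equation}\label{doob}
\big\|\max_i|\E(g|\F_i)|\big\|_2\le4\|g\|_2,\qquad \Big\|\sum_i\E(g_i|\F_i)\Big\|_q\le q^2\Big\|\sum_ig_i\Big\|_q .
\end{equation}
Second, the $3$-variation of a martingale with final value $g$ has $L^2$ norm at most $C\|g\|_2$ (L\'epingle \cite{L}). Third, martingale differences $d_k$ with values in the lattice $X=\ell^{8/3}(\ell^4)$ satisfy, for $1<q<\infty$,
\begin{equation}\label{lattice}
\Big\|\sum_kd_k\Big\|_{L^q(X)}\le C_q\Big\|\Big(\sum_k|d_k|^2\Big)^{1/2}\Big\|_{L^q(X)},
\end{equation}
where the square function is taken in each coordinate \cite{R}. We use \eqref{lattice} through the following form of Kolmogorov's continuity argument.

\begin{Lemma}\label{holder}
Let $e_k$ be martingale differences with $|e_k|=1$. Let $a_{l,k}$ be finitely many coefficients, predictable in $k$, and put $m_l=\sum_ka_{l,k}^2$. There is a random variable $Y$ with $\|Y\|_q\le C_q\|(\sum_lm_l)^{3/8}\|_q$ for $1<q<\infty$, such that for every choice of intervals $I_l$,
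$$\sum_l\Big|\sum_{k\in I_l}a_{l,k}e_k\Big|^2\le Y^2\Big(\sum_l\sum_{k\in I_l}a_{l,k}^2\Big)^{1/4}.$$
\end{Lemma}

\begin{proof}
Cut the real interval $[0,m_l)$ into consecutive intervals $J_{l,k}$ of length $a_{l,k}^2$. For a real interval $D$ put
$$B_l(D)=\sum_{k:\,a_{l,k}\ne0}\frac{|D\cap J_{l,k}|}{|J_{l,k}|}\,a_{l,k}e_k .$$
This is a martingale sum with square function at most $|D\cap[0,m_l)|^{1/2}$. Let $Y_l^4=\sum_D|D|^{-1/2}|B_l(D)|^4$, summed over dyadic $D\subset[0,\infty)$. Since
$$\sum_D|D|^{-1/2}|D\cap[0,m_l)|^2\le Cm_l^{3/2},$$
inequality \eqref{lattice} gives the stated bound for $Y=C(\sum_lY_l^{8/3})^{3/8}$. Up to a null set, every interval $J$ is a disjoint union of dyadic intervals with at most two of each length. Hence $|B_l(J)|\le CY_l|J|^{1/8}$, and H\"older's inequality in $l$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{mart}}
Most of the work goes into the following estimate.

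\begin{Proposition}\label{key}
Let $\kappa=(\kappa_q)_{q\ge1}$ be a sequence of positive numbers, and suppose that
\begin{equation}\label{class}
\E\,\mu(Q)^q\le\kappa_q,\qquad q=1,2,\dots
\end{equation}
Then $\|S^*\|_q\le C(\kappa,q)$ for every $q$.
\end{Proposition}

Fix $N$ and the enumeration. Put $r=512$, and let $K\ge1$ be the least constant such that
$$\E\,\NN(\lambda)\le K\lambda^{-r}$$
for $0<\lambda\le1$ and all arrays satisfying \eqref{class}. It is finite because $\NN(\lambda)\le N^2$. Let
$$0<\eta\le K^{-1/(2r)},\qquad\delta=\eta^{64}.$$
Then $\E\,\NN(\eta)\le\eta^{-3r}$ for all arrays satisfying \eqref{class}. Until the proposition is proved we consider only such arrays. A set $E$ is {\em light} if $\mu(E)\le\delta$.

A statement holds {\em with high probability} if, for every $M$, it fails with probability $O(\eta^M)$. In proving such a statement we fix $M$ and may assume that $\eta$ is small. A number is {\em polynomial} if it is $O(\eta^{-M'})$, where $M'$ may depend on $M$. Thus polynomially many statements, each true with high probability, hold together outside an event of probability $O(\eta^M)$.

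The implied constants may depend on $M$ and $\kappa$. They never depend on $N$, $K$, $\eta$, the enumeration, the array, or the stopping times and random variables in the statements. In bounds of the form $\|E\|\le C\eta$ the constant is absolute. By \eqref{class}, $\mu(Q)\le1/\eta$ with high probability.

\subsection*{Vertical and horizontal strips}
A {\em column list} is a finite family of pairs $(\tau,z)$, where $z\ge0$ is an $\X_\tau$-measurable integer. A number is {\em known at column $j$} if it equals $z$ for a pair in the list with $\tau\le j$. Row lists, and numbers known at row $k$, are defined by transposition.

\begin{Lemma}\label{lists}
Fix $M$. Any column list and row list of polynomial length can be enlarged to lists of polynomial length such that, outside an event of probability $O(\eta^M)$, the following statements and their transposes hold.
\begin{enumerate}
\item[(a)] The numbers $0,N,N^2$ are known at column $0$. If no number in $(p,p']$ is known at column $j$, then $V[0,j)\cap H[p,p')$ and $V[0,j)\cap T[p,p')$ have norm at most $2\eta$.
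\item[(b)] If $B=V[j,j')\cap H[k,k')\cap T[t,t')$ is light and $k,k',t,t'$ are known at column $j$, then $|S(B)|\le\eta$.
\item[(c)] A light box contained in one column has norm at most $\eta$.
\item[(d)] For each $u\in[0,N]$, some stopping time $\tau$ of the list satisfies $\tau\ge u$ and $\|V[u,\tau-1)\|\le\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $G=\lceil\eta^{-3r-M}\rceil$. Then $\NN(\eta)<G$ outside an event of probability $\eta^M$. Let $\tau_0,\dots,\tau_G$ be the first points of the vertical $\eta$-net of $Q$, with missing points set equal to $N$. These are stopping times. Pair each $\tau_l$ with $0,N,N^2$ and with the first $G$ points of the horizontal and time $\eta$-nets of $V[0,\tau_l)$. This gives (a) and (d).

Apply Lemma \ref{holder} to the signs $y_{k+1}$ and the coefficients $c_{l,k}$, and call the resulting variable $Y$. The box in (c) has norm at most $Y\delta^{1/8}$.

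For (b), fix four pairs of the list, with numbers $k,k',t,t'$, and let $\tau$ be the largest of their stopping times. Put
$$f_l=1_{\{l\ge\tau\}}\sum_{m:\ (l,m)\in H[k,k')\cap T[t,t')}c_{l,m}y_{m+1}.$$
Then $f_l$ is $\X_l$-measurable, and $m$ runs through an interval. Hence $\sum_lf_l^2\le Y^2\mu(Q)^{1/4}$. Apply Lemma \ref{holder} again, to the single martingale $\sum_lf_lx_{l+1}$, and call the resulting variable $Y'$. If $j\ge\tau$ and $B$ is light, then
$$|S(B)|\le Y'\Big(\sum_{j\le l<j'}f_l^2\Big)^{1/8}\le Y'Y^{1/4}\eta^2 .$$
Each moment of $Y$ and $Y'$ is bounded in terms of $\kappa$. A union bound over the four pairs gives (b) and (c).
\end{proof}

The next lemma is deterministic. It is here that we use the fact that every $L_t$ is a lower set.

\begin{Lemma}\label{band}
Assume {\rm(a)--(c)} and their transposes, and let $V[a,b)$ be light.
\begin{enumerate}
\item[(i)] Every rectangle $R\subset V[a,b)$ satisfies $|S(R)|\le14\eta$.
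\item[(ii)] If $a$ is known at row $k_1$ and $H[k_0,k_1)$ is light (possibly empty), then $\|V[a,b)\cap H[k_0,N)\|\le C\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) It suffices to prove the bound $7\eta$ for $R=[j,j')\times[0,k)$. If no number in $(j,j']$ is known at row $k$, use (a). Otherwise let $u\le u'$ be the least and greatest such numbers. By (a) and (c), the columns of $R$ outside $[u,u')$ contribute at most $5\eta$. What remains is the difference of $V[u,u')$ and $[u,u')\times[k,N)$. The first is controlled by (b) and the second by its transpose.

(ii) Fix $t\ge0$. Let $h(j)$ be the number of sites of $L_t$ in column $j$; it is nonincreasing in $j$. Let $b'$ be the first $j\in[a,b)$ with $h(j)<k_0$, and $b'=b$ if there is none. Put $A(j)=S(L_t\cap V[a,j))$. We claim that for each $j\in[a,b')$,
\begin{equation}\label{dich}
|A(j)|\le32\eta\quad\text{or}\quad |A(j')-A(j)|\le3\eta\ \text{ for all }j'\in[j,b].
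\end{equation}
Put $k=h(j)\ge k_0$. Let $s$ be the largest number $\le t$ known at column $j$, and $s'$ the largest number $\le t$ known at row $k$.

Suppose that $s\ge s'$. The box $T[s,t)\cap V[j,j')$ lies in $T[s',t)\cap H[0,k)$, so its norm is at most $2\eta$ by (a). Also $|S(L_s\cap V[j,j'))|\le\eta$ by (b). This gives the second alternative.

Suppose that $s<s'$. The set $L_t\cap V[a,j)$ is the disjoint union of
$$[a,j)\times[0,k),\qquad T[s',t)\cap U(a,k),\qquad E=L_{s'}\cap U(a,k).$$
The first contributes at most $14\eta$ by (i). The second lies in $T[s,t)\cap V[0,j)$ and contributes at most $2\eta$. Let $k'=\max(k,k_1)$. Both $a$ and $s'$ are known at row $k'$, so $|S(E\cap H[k',N))|\le\eta$. Let $k''$ be the first row in $[k,k')$ with $(a,k'')\notin L_{s'}$, and $k''=k'$ if there is none. Then
$$E\cap H[k,k')=\big(L_{s'}\cap H[k,k'')\big)\setminus\big([0,a)\times[k,k'')\big).$$
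The two sets on the right are nested and lie in the light strip $H[k_0,k_1)$. By the transposes of (b) and (i) they contribute at most $15\eta$. This proves \eqref{dich}.

We have $A(0+a)=0$, and $A$ changes by at most $\eta$ at each column. Applying \eqref{dich} at the first $j$ with $|A(j)|>32\eta$ shows that $|A|\le36\eta$ on $[a,b']$.

Now let $j\le b$ and $k\ge k_0$ be arbitrary. Let $j'$ be the first column in $[a,j)$ with $h(j')<k$, and $j'=j$ if there is none. Then $j'\le b'$ and
$$S\big(L_t\cap([a,j)\times[k,N))\big)=A(j')-S\big([a,j')\times[0,k)\big),$$
which has modulus at most $50\eta$. The sum over any box in $V[a,b)\cap H[k_0,N)$ is a signed sum of eight expressions of this form.
\end{proof}

\begin{Corollary}\label{strips}
The following hold with high probability.
\begin{enumerate}
\item[(i)] Let $\sigma$ and a $\Y_\sigma$-measurable integer $a\ge0$ be given. Whenever $V[a,b)$ is light, $\|V[a,b)\cap H[\sigma,N)\|\le C\eta$.
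\item[(ii)] There are at most $\delta^{-3}$ disjoint vertical strips of norm greater than $C_1\eta$, where $C_1$ is absolute.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), put $(\sigma,a)$ in the row list and use Lemma \ref{band} with $k_0=k_1=\sigma$.

For (ii), let $C_1=C+3$, with $C$ from Lemma \ref{band}. Suppose first that a light vertical strip contains disjoint strips $V[a_l,b_l)$, $1\le l\le m$, numbered from the left and each of norm greater than $C_1\eta$. Let $k_l$ be the first row at which a number in $(a_l,b_l]$ is known. It exists by (a). The part of $V[a_l,b_l)$ below row $k_l$ has norm at most $3\eta$.

If $l\ge2$ and $H[k_l,k_{l-1})$ were light, we could apply Lemma \ref{band}(ii) with $a\in(a_{l-1},b_{l-1}]$ and $b=b_l$. It would bound the norm of the remaining part by $C\eta$, which is impossible. Hence $k_1>k_2>\cdots$, and none of the strips between these rows is light. So $m\le1+\mu(Q)/\delta$.

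In a general family, form consecutive groups of $\lfloor\mu(Q)/\delta\rfloor+2$ strips. No complete group lies in a light vertical strip. The family therefore has at most $(2+\mu(Q)/\delta)^2\le\delta^{-3}$ members.
\end{proof}

\subsection*{Time strips}
Many large time strips will produce alternating times $s_l$ and $t_l$, measurable for $\X_\tau$ and $\Y_\sigma$ respectively. We want to enclose a time strip between them in a light set $G$ which is {\em adapted}, meaning that $\{i\in G\}\in\F_i$ for all $i$. Then $c1_G$ is an array satisfying \eqref{class}, and Corollary \ref{strips} applies to it. We first do this under an extra condition on the columns.

\begin{Lemma}\label{hull}
Let $\tau\le\tau'$ and $\sigma$ be stopping times. Let $s_1,\dots,s_6$ be $\X_\tau$-measurable integers, and let $t_1,\dots,t_4,u,u'$ be $\Y_\sigma$-measurable integers. Let $\mathcal E$ be the event that $T[s_1,s_6)$ is light and
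$$s_1<t_1<s_2<t_2<s_3<s_4<t_3<s_5<t_4<s_6,\qquad\tau\le u\le\tau'\le u'.$$
Put $W=T[s_3,s_4)$. With high probability, $\mathcal E$ implies $\|W\cap U(u',\sigma)\|\le C\eta$.
\end{Lemma}

\begin{proof}
Fix $M$ and put $\ep=\eta^M$. We may restrict attention to $\sigma<N$. Define
$$F_k(j,t)=\PP(\tau\le j,\ s_2<t\,|\,\Y_k)+\PP(\tau\le j,\ s_5<t\,|\,\Y_k).$$
This is $\F_{j,k}$-measurable and nondecreasing in $t$. For $j\le j'$,
\begin{equation}\label{mono}
0\le F_k(j',t)-F_k(j,t)\le F_k(j',\infty)-F_k(j,\infty).
\end{equation}
Let $\alpha=(\alpha_0,\alpha_1,\alpha_2)\in(\ep\Z\cap[-1,3])^3$. Let $j_k$ be the least $j\ge0$ with $F_k(j,\infty)\ge\alpha_0$, and $j_k=\infty$ if there is none. Put
$$\Theta_k=\{t:\alpha_1\le F_k(j_k,t)\le\alpha_2\},\qquad G_\alpha=\{(j,k):j\ge j_k,\ n(j,k)\in\Theta_k\}.$$
The set $G_\alpha$ is adapted. We say that $\alpha$ {\em serves} row $k$ if
$$j_k\le\tau'\quad\text{and}\quad[s_3,s_4)\subset\Theta_k\subset[s_1,s_6).$$
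This event belongs to $\X_{\tau'}$.

{\em Step 1.} We show that on $\mathcal E$, outside an event of probability $O(\ep)$, the rows $[\sigma,N)$ split into at most $\ep^{-3}$ intervals, each served by one $\alpha$.

For $k\ge\sigma$, the processes $F_k(u,\infty)$, $F_k(u,t_2)$ and $F_k(u,t_3)$ are martingales with values in $[0,2]$. Start a new interval whenever one of them has moved by more than $\ep$ since the start of the current interval. By orthogonality the expected number of intervals is $O(\ep^{-2})$. So there are at most $\ep^{-3}$ of them outside an event of probability $O(\ep)$.

Every event $A$ satisfies $\PP(A,\ \min_k\PP(A|\Y_k)<20\ep)\le20\ep$. Apply this to $\{\tau\le u,\ t_1<s_2<t_2\}$ and to $\{\tau\le u,\ t_3<s_5<t_4\}$. We may then assume that for all $k\ge\sigma$,
\begin{equation}\label{gaps}
F_k(u,t_2)-F_k(u,t_1)\ge20\ep,\qquad F_k(u,t_4)-F_k(u,t_3)\ge20\ep .
\end{equation}
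For each interval we can choose $\alpha$ so that, throughout the interval,
\begin{gather*}
0\le F_k(u,\infty)-\alpha_0\le3\ep,\\
3\ep\le F_k(u,t_2)-\alpha_1\le6\ep,\qquad0\le\alpha_2-F_k(u,t_3)\le3\ep .
\end{gather*}
Then $j_k\le u\le\tau'$, and \eqref{mono} gives $0\le F_k(u,t)-F_k(j_k,t)\le3\ep$ for all $t$. Together with \eqref{gaps} this yields $[t_2,t_3]\subset\Theta_k\subset(t_1,t_4)$. So $\alpha$ serves the interval.

Now put $k_0=N$, and let $k_{l+1}$ be the least $k\in[0,k_l]$ such that one $\alpha$ serves all rows in $[k,k_l)$. These integers are $\X_{\tau'}$-measurable. By what we have shown,
$$k_{l+1}\le\sigma<k_l\quad\text{for some }l<\ep^{-3}.$$
We treat the rows below and above $k_l$ separately.

{\em Step 2.} Let $\alpha$ serve $[k_{l+1},k_l)$. The strip $H[k_{l+1},k_l)$ is light for the array $c1_{G_\alpha}$. This array agrees with $c$ on the box
$$B=W\cap V[u',N)\cap H[\sigma,k_l).$$
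Apply the transpose of Corollary \ref{strips}(i) to $c1_{G_\alpha}$, with the stopping time $\tau'$ and the integer $k_{l+1}$. A union bound over $\alpha$ and $l$ gives $\|B\|\le C\eta$.

{\em Step 3.} Fix $l$, and put $v=k_l$ and $\theta=\ep^4$. It remains to show that
$$\mathcal B=\mathcal E\cap\{\sigma\le v\}\cap\{\|W\cap U(u',v)\|>C\eta\}$$
has probability $O(\theta)$. Define the $\F_{j,k}$-measurable weights
$$\pi(j,k,s,s')=\PP(\tau'=j,\ v=k,\ s_2=s,\ s_5=s'\,|\,\Y_k).$$
Their total has expectation $1$, so it is at most $1/\theta$ outside an event of probability $\theta$. Call $(j,k,s,s')$ {\em good} if $j\le u'$, $k\le v$, $t_1<s<t_2$ and $t_3<s'<t_4$.

Let $A=\{\tau'\le u',\ t_1<s_2<t_2,\ t_3<s_5<t_4\}$ and $\pi_k=\PP(A,\ v=k\,|\,\Y_k)$. For $\sigma\le k\le v$, the good quadruples with second entry $k$ have total weight $\pi_k$. Moreover,
$$\PP\Big(A,\ \sigma\le v,\ \sum_{k=\sigma}^v\pi_k\le\theta\Big)=\E\sum_{k\ge\sigma}\pi_k1_{\{\pi_\sigma+\dots+\pi_k\le\theta\}}\le\theta .$$
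Thus on $\mathcal B$, outside an event of probability $2\theta$, the total weight is at most $1/\theta$ and the good weight is at least $\theta$.

Attach an independent auxiliary uniform variable in $[0,1]$ to each quadruple, and select the quadruple if this variable is less than $\theta\pi(j,k,s,s')$. Let $G$ be the union of the boxes $U(j,k)\cap T[s,s')$ over the selected quadruples. For fixed auxiliary variables, $G$ is adapted.

On the part of $\mathcal B$ just described, the conditional probability that exactly one quadruple is selected, and that it is good, is at least $e^{-2}\theta^2$. In that case $G$ is light and contains $W\cap U(u',v)$. Hence, for the array $c1_G$, the whole square $Q$ is light and has norm greater than $C\eta$. By Corollary \ref{strips}(i) with $a=0$ and stopping time $0$, this has probability $O(\theta^3)$, uniformly in the auxiliary variables. Fubini's theorem gives $\PP(\mathcal B)=O(\theta)$.
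\end{proof}

The next two lemmas remove the condition on the columns. The first uses a discrete Green formula of the kind introduced by Cairoli and Walsh \cite{CW}. Given $\tau$ and $\sigma$, write
$$f_{j,k}=\PP(\tau\le j\,|\,\Y_k),\qquad g_{j,k}=\PP(\sigma\le k\,|\,\X_j).$$
Both are $\F_{j,k}$-measurable.

\begin{Lemma}\label{green}
Let $\tau\le\tau'$ and $\sigma\le\sigma'$ be stopping times. Let $u$ be a $\Y_{\sigma'}$-measurable integer and $v$ an $\X_{\tau'}$-measurable integer, and let $\ep>0$ be small. There is an $\X_{\tau'}$-measurable set $\Lambda$ of at most $C\ep^{-9}$ integers with the following property. Outside an event of probability $C\ep$, the set $\Lambda$ meets $[\sigma,\sigma']$ whenever $\tau'\le u$, $\sigma'\le v$, and the four numbers
\begin{equation}\label{four}
\begin{gathered}
f_{u,\sigma}-f_{\tau-1,\sigma},\qquad f_{\tau',\sigma'}-f_{\tau-1,\sigma'},\\
g_{\tau,v}-g_{\tau,\sigma-1},\qquad g_{\tau',\sigma'}-g_{\tau',\sigma-1}
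\end{gathered}
\end{equation}
are at most $\ep^3$.
\end{Lemma}

\begin{proof}
Put
\begin{align*}
d_{j,k}&=(f_{j,k+1}-f_{j,k})(g_{j+1,k}-g_{j,k}),\\
w_{j,k}&=(f_{j+1,k+1}-f_{j,k+1})(g_{j+1,k+1}-g_{j+1,k}),\\
\phi_{j,k}&=f_{j,k}(g_{j+1,k}-g_{j,k}),\qquad\psi_{j,k}=f_{j,k+1}(g_{j,k+1}-g_{j,k}).
\end{align*}
Expanding both sides shows that
\begin{equation}\label{stokes}
d_{j,k}-w_{j,k}=\phi_{j,k+1}-\phi_{j,k}-\psi_{j+1,k}+\psi_{j,k}.
\end{equation}
Since $f$ increases in $j$, $g$ increases in $k$, and both lie in $[0,1]$, summation by parts gives
\begin{equation}\label{edges}
\begin{gathered}
\Big|\sum_{a\le j<b}\phi_{j,k}-f_{a,k}(g_{b,k}-g_{a,k})\Big|\le f_{b,k}-f_{a,k},\\
0\le\sum_{a\le k<b}\psi_{j,k}\le g_{j,b}-g_{j,a}.
\end{gathered}
\end{equation}
Let $Z_{j,k}$ and $Z'_{j,k}$ be the sums of $d-w$ and of $d$ over $[0,j)\times[0,k)$. By \eqref{stokes} and \eqref{edges}, $|Z_{N,N}|\le C$. By conditional independence,
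$$w_{j,k}=\PP(\tau=j+1,\ \sigma=k+1\,|\,\F_{j+1,k+1}),$$
so $\|\sum_Qw\|_2\le4$ by \eqref{doob}. Hence $\|Z'_{N,N}\|_2\le C$.

Each $d_{j,k}$ is an $\F_{j,k}$-measurable multiple of $x_{j+1}y_{k+1}$, so $Z'_{j,k}=\E(Z'_{N,N}|\F_{j,k})$. The $3$-variation of $k\mapsto Z'_{j,k}$ is therefore at most the conditional expectation, given $\X_j$, of that of $k\mapsto Z'_{N,k}$. By the inequalities of L\'epingle and Doob, and since $w\ge0$, the maximum over $j$ of the $3$-variation of $k\mapsto Z_{j,k}$ has $L^2$ norm at most $C$. Outside an event of probability $C\ep$ it is at most $1/\ep$.

For $j=\tau$ and $j=\tau'$, start at row $0$ and record each row at which $Z_{j,\cdot}$ has moved by more than $\ep^2/10$ since the previous record. Keep at most $1000\ep^{-9}$ records in each column, and let $\Lambda$ be the set of these rows. Outside the exceptional event no record is lost.

Given $\Y_{\sigma'}$, the function $j\mapsto f_{j,\sigma'}$ is the distribution function of $\tau$, and $f_{u,\sigma}$ is a constant. Therefore
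$$\PP\big(|f_{\tau,\sigma'}-f_{u,\sigma}|\le\ep,\ \ f_{\tau,\sigma'}-f_{\tau-1,\sigma'}\le\ep^3\big)\le2\ep+\ep^3 .$$
Discard this event and its transpose. The hypotheses then imply
$$|f_{\tau,\sigma'}-f_{\tau,\sigma}|\ge\ep-\ep^3,\qquad|g_{\tau',\sigma}-g_{\tau,\sigma}|\ge\ep-\ep^3 .$$
Summing \eqref{stokes} over $[\tau,\tau')\times[\sigma,\sigma')$ and using \eqref{edges} and \eqref{four}, we get
$$Z_{\tau',\sigma'}-Z_{\tau',\sigma}-Z_{\tau,\sigma'}+Z_{\tau,\sigma}=(f_{\tau,\sigma'}-f_{\tau,\sigma})(g_{\tau',\sigma}-g_{\tau,\sigma})+O(\ep^3).$$
So in one of the columns $\tau,\tau'$, the values of $Z$ at rows $\sigma$ and $\sigma'$ differ by at least $\ep^2/4$. That column has a record in $(\sigma,\sigma']$.
\end{proof}

A {\em step} from $(\tau,\sigma)$ is a triple $(\tau',\sigma',z)$, where $\tau'\ge\tau$ and $\sigma'\ge\sigma$ are stopping times. Steps are of two kinds. In a {\em column step} the integer $z$ is $\Y_{\sigma'}$-measurable, and the step is {\em valid} on the event $\tau\le z\le\tau'$. In a {\em row step} $z$ is $\X_{\tau'}$-measurable, and the step is valid on the event $\sigma\le z\le\sigma'$.

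\begin{Lemma}\label{cover}
Given $\tau$, $\sigma$ and $M$, there are polynomially many steps from $(\tau,\sigma)$ such that, outside an event of probability $O(\eta^M)$, every light box $W$ satisfies
$$\|W\cap U(\tau,\sigma)\|\le12\eta+3\max\|W\cap U(\tau',\sigma')\|,$$
where the maximum is over the valid steps.
\end{Lemma}

\begin{proof}
Take lists as in Lemma \ref{lists}, of length at most $G$, and put $\ep=\eta^MG^{-2}$. Let $P_k$ consist of $N$ and the quantiles $\min\{j:f_{j,k}\ge l\ep^3\}$, $1\le l\le\ep^{-3}$. This set is $\Y_k$-measurable. If it misses $[a,b]$, then $f_{b,k}-f_{a-1,k}\le\ep^3$. Define the $\X_j$-measurable set $P'_j$ from $g$ in the same way.

Let $u_0$ be the least element of $P_\sigma$ which is at least $\tau$, and $v_0$ the least element of $P'_\tau$ which is at least $\sigma$. By (c) and (d) there is a valid column step $(\tau',\sigma,u_0)$ with
$$\|W\cap U(u_0,\sigma)\|\le2\eta+\|W\cap U(\tau',\sigma)\|.$$
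Here $\tau'$ is the maximum of $\tau$ and a stopping time of the list. A row step deals with $U(\tau,v_0)$ in the same way. This leaves $R=[\tau,u_0)\times[\sigma,v_0)$.

Now let $\sigma'$ be the first row $\ge\sigma$ at which some $u\in(\tau,u_0)$ is known. Let $\tau'$ be the first column $\ge\tau$ at which some $v\in(\sigma,v_0)$ is known. If either does not exist, then $\|W\cap R\|\le3\eta$ by (a) and (c). Otherwise the same properties show that the part of $W\cap R$ below row $\sigma'$, and the part to the left of column $\tau'$, each have norm at most $4\eta$.

The quadruple $(\tau',v,\sigma',u)$ coincides with one of $G^2$ fixed choices of stopping times and measurable integers, obtained by taking a pair from each list and taking maxima with $\tau$ and $\sigma$. Apply Lemma \ref{green} to every such choice, and discard the exceptional events. It remains to find $z$ making $(\tau',\sigma',z)$ valid.

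If $u\le\tau'$ take $z=u$, and if $v\le\sigma'$ take $z=v$. If $P_{\sigma'}$ meets $[\tau,\tau']$, or $P'_{\tau'}$ meets $[\sigma,\sigma']$, take $z$ in the intersection. In the remaining case all hypotheses of Lemma \ref{green} hold, because $u<u_0$ and $v<v_0$, and we take $z\in\Lambda$. Every step used belongs to a fixed family of polynomial size.
\end{proof}

\begin{Lemma}\label{inter}
Let $s_1,\dots,s_6$ be $\X_\tau$-measurable integers and $t_1,\dots,t_6$ be $\Y_\sigma$-measurable integers. With high probability, if $s_1<t_1<s_2<\dots<s_6<t_6$ and $T[s_1,t_6)$ is light, then $\|T[t_3,s_4)\cap U(\tau,\sigma)\|\le C\eta$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{cover} three times in succession. Each time increase $M$ enough to allow a union bound over the steps already constructed. We obtain polynomially many chains of steps $(\tau_l,\sigma_l,z_l)$, $l=1,2,3$, starting from $(\tau,\sigma)$. It suffices to bound $\|T[t_3,s_4)\cap U(\tau_3,\sigma_3)\|$ for each chain, on the event that its three steps are valid.

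Two of the steps, say those with indices $l<l'$, are of the same kind. If they are column steps, then
$$\tau\le z_l\le\tau_l\le z_{l'}\le\tau_3,$$
and $z_l,z_{l'}$ are $\Y_{\sigma_3}$-measurable. Apply Lemma \ref{hull} with the stopping times $\tau,\tau_l,\sigma_3$ and the ten times $s_1,t_1,s_2,t_2,s_3,s_4,t_4,s_5,t_5,s_6$. If they are row steps, apply its transpose with $t_1,s_2,t_2,s_3,t_3,t_4,s_5,t_5,s_6,t_6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We first show that, for an absolute constant $C_0\ge C_1$,
\begin{equation}\label{count}
\NN(C_0\eta)\le\delta^{-8}=\eta^{-r}\quad\text{with high probability.}
\end{equation}
Corollary \ref{strips}(ii) covers vertical and horizontal strips. It also shows that the vertical and horizontal $C_1\eta$-nets of $Q$ divide $[0,N]^2$ into at most $(\delta^{-3}+1)^2$ cells.

Take lists as in Lemma \ref{lists}. Suppose that more than $\delta^{-8}$ disjoint strips $T[p,p')$ have norm greater than $C_0\eta$. Attach to each the first column and the first row at which a number in $(p,p']$ is known. These exist by (a). Since $\mu(Q)\le1/\eta$, there are $13$ of the strips which lie in one light time strip and whose attached points lie in one cell. Let $J$ be the seventh of them in the order of time.

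From the other twelve choose alternately a number known at the attached column and a number known at the attached row. This gives $s_1<t_1<\dots<s_6<t_6$, with $T[s_1,t_6)$ light and $J\subset T[t_3,s_4)$. Let $\tau$ be the largest of the six columns used, and $\sigma$ the largest of the six rows. All these data come from twelve pairs of the lists. So Lemma \ref{inter} and a union bound give $\|J\cap U(\tau,\sigma)\|\le C\eta$.

Let $j$ be the column attached to $J$. By (a) and (c), $\|J\cap V[0,j)\|\le3\eta$. Since the attached points lie in one cell, $\|V[j,\tau)\|\le C_1\eta$. The same holds for rows. Hence $\|J\|\le(C+2C_1+6)\eta$, a contradiction if $C_0$ is large. This proves \eqref{count}.

Let $0<\lambda\le1$ and $\eta_0=\lambda K^{-1/(2r)}/C_0$. By \eqref{count}, $\PP(\NN(\lambda)>\eta^{-r})=O(\eta^M)$ for all $\eta\le\eta_0$ and all $M$. Therefore
\begin{equation}\label{boot}
\|\NN(\lambda)\|_q\le C(\kappa,q)\,K^{1/2}\lambda^{-r}.
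\end{equation}
This holds for every array satisfying \eqref{class}. Taking $q=1$ gives $K\le C(\kappa)K^{1/2}$, so $K$ is bounded in terms of $\kappa$ alone. Finally, the time $1$-net of $Q$ shows that
$$S^*\le(\NN(1)+1)\big(1+\mu(Q)^{1/2}\big),$$
and the proposition follows from \eqref{boot}.
\end{proof}

To finish the proof of Theorem \ref{mart} we localize the proposition and then use the atomic decomposition of two-parameter martingales, as in Bernard \cite{B}.

\begin{Lemma}\label{local}
Let $0<\rho\le1$. If $\PP(\mu(Q)>0)\le\rho$ and $\E\,\mu(Q)^q\le\kappa_q\rho$ for $q=1,2,\dots$, then $\E(S^*)^q\le C(\kappa,q)\rho$.
\end{Lemma}

\begin{proof}
Let $m=\lceil1/\rho\rceil$. Divide a square of side $mN$ into blocks of side $N$. Place independent copies of the array on the diagonal blocks, each using the signs of its own block, and put zero elsewhere. Order the blocks lexicographically and use the given enumeration inside each block. This is an enumeration of the large square.

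Expanding the powers of the total mass and using $m\rho\le2$, we see that the large array satisfies \eqref{class} with a sequence depending only on $\kappa$. Its maximal function $\widetilde S^*$ is at least half that of each copy. Let $\theta=\PP(S^*>\lambda)$, where $\lambda>0$. Then $m\theta\le2$, so
$$\PP(2\widetilde S^*>\lambda)\ge1-(1-\theta)^m\ge\theta/(3\rho).$$
Now apply Proposition \ref{key} to $\widetilde S^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mart}]
For $l\in\Z$ put $\Omega_l=\{\mu(Q)>4^l\}$ and $\Omega'_l=\{\max_i\PP(\Omega_l|\F_i)>1/2\}$. By \eqref{doob}, $\PP(\Omega'_l)\le C\PP(\Omega_l)$. The sets
$$G_l=\{i:\PP(\Omega_l|\F_i)>1/2\ge\PP(\Omega_{l+1}|\F_i)\}$$
are adapted and disjoint, and they cover all sites with $c_i\ne0$. The set $G_l$ is empty outside $\Omega'_l$, and
$$\mu(G_l)\le2\sum_i\E\big(c_i^21_{\Omega'_l\setminus\Omega_{l+1}}\,\big|\,\F_i\big).$$
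So \eqref{doob} gives $\|\mu(G_l)\|_q\le2q^24^{l+1}\PP(\Omega'_l)^{1/q}$. Let $S_l^*$ be the maximal function of $c1_{G_l}$. Lemma \ref{local}, applied to $2^{-l}c1_{G_l}$, gives $\E(S_l^*)^q\le C_q2^{lq}\PP(\Omega_l)$. For an integer $q>2p$ we obtain
\begin{align*}
\PP(S^*>2^m)&\le\PP(\Omega'_m)+\sum_{l<m}\PP\big(3S^*_l>2^{(l+m)/2}\big)\\
&\le C_q\sum_{l\le m}2^{(l-m)q/2}\,\PP(\Omega_l).
\end{align*}
Multiplying by $2^{mp}$ and summing over $m$ proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $R_j$ be the Fourier projection on $\R$ to $2^j\le|\xi|<2^{j+1}$, and put $R_{j,k}=R_j\otimes R_k$. A set $D\subset\Z^2$ is a {\em lower set} if $i'\le i\in D$ implies $i'\in D$, the order being coordinatewise. By density we may assume in this section that $\widehat f$ is smooth and compactly supported away from the axes.

\begin{Proposition}\label{blocks}
Let $\mathcal D$ be a family of lower sets in $\Z^2$, totally ordered by inclusion. For $1<p<\infty$,
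$$\Big\|\sup_{D\in\mathcal D}\Big|\sum_{i\in D}R_if\Big|\Big\|_p\le C_p\|f\|_p,$$
with $C_p$ independent of $\mathcal D$.
\end{Proposition}

\begin{proof}
We use the familiar almost orthogonality between Littlewood--Paley pieces and martingale differences (compare \cite{GHS,JSW}). Let $E_j$ be the averaging operator over dyadic intervals of length $2^{-j}$. Put $\Delta_j=E_{j+1}-E_j$ and $\Delta_{j,k}=\Delta_j\otimes\Delta_k$. We claim that $\Phi_l=\sum_j\Delta_{j+l}R_j$ satisfies
\begin{equation}\label{decay}
\|\Phi_l\|_{L^p(\R)\to L^p(\R)}\le C_p2^{-a|l|},\qquad a=a(p)>0 .
\end{equation}
A bound uniform in $l$ holds for every $1<p<\infty$, by the martingale square function inequality, Stein's inequality for conditional expectations and the Littlewood--Paley inequality. So by interpolation it suffices to prove \eqref{decay} for $p=2$.

Let $g=R_jg$. If $l\ge0$, Poincar\'e's inequality gives $\|\Delta_{j+l}g\|_2\le C2^{-l}\|g\|_2$. If $l<0$, write $g=G'$ with $\|G\|_2\le C2^{-j}\|g\|_2$, and put $h=2^{-j-l-1}\ge2^{-j}$. Then
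\begin{align*}
\|E_{j+l+1}g\|_2^2&\le\frac4h\sum_{\nu\in\Z}|G(\nu h)|^2\\
&\le\frac Ch\big(2^j\|G\|_2^2+2^{-j}\|g\|_2^2\big)\le C2^l\|g\|_2^2 .
\end{align*}
Orthogonality in $j$ now gives \eqref{decay}.

For $l\in\Z^2$ put $f_l=(\Phi_{l_1}\otimes\Phi_{l_2})f$. Since $\Delta_{i+l}f_l=\Delta_{i+l}R_if$,
$$\sum_{i\in D}R_if=\sum_{l\in\Z^2}\ \sum_{i\in D+l}\Delta_if_l .$$
Only finitely many $\Delta_if_l$ are nonzero. On a sufficiently large dyadic square, regard the binary digits of the two coordinates as the signs $x_j,y_k$. After a shift of indices, the real and imaginary parts of $\Delta_{j,k}f_l$ have the form $c_{j,k}x_{j+1}y_{k+1}$. Nested lower subsets of $Q$ are all of the form $L_t$ for a single enumeration: list their successive differences one after another, each in lexicographic order. Applying Theorem \ref{mart} on each square, and then the square function inequality, gives
$$\Big\|\sup_{D\in\mathcal D}\Big|\sum_{i\in D+l}\Delta_if_l\Big|\Big\|_p\le C_p\|f_l\|_p\le C_p2^{-a(|l_1|+|l_2|)}\|f\|_p .$$
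Summing over $l$ completes the proof.
\end{proof}

The remaining error is handled by a square function, as in \cite{ST}. Let $\chi_n$ be the multiplier of $\sum_{j+\beta k\le n}R_{j,k}$. Since $\beta>0$, these index sets are nested lower sets, and Proposition \ref{blocks} applies. For $n\in\Z$ and $1\le s\le2$, let $A_{n,s}$ be the operator with multiplier
$$e_{n,s}(\xi)=m\big(2^{-n}s|\xi_1||\xi_2|^\beta\big)-m(0)\chi_n(\xi).$$
On the frequency block of $R_{j,k}$ we have
$$\big|\partial_s^{\,a_0}(\xi_1\partial_1)^{a_1}(\xi_2\partial_2)^{a_2}e_{n,s}\big|\le C2^{-|j+\beta k-n|},\qquad a_0,a_1,a_2\in\{0,1\}.$$
Hence $\sum_n\pm e_{n,s}$ and $\sum_n\pm\partial_se_{n,s}$ satisfy the hypotheses of the Marcinkiewicz theorem \cite[Chapter IV]{S}, uniformly in $s$ and in the signs. We also have
$$\sup_{n,s}|A_{n,s}f|\le\Big(\sum_n|A_{n,1}f|^2\Big)^{1/2}+\int_1^2\Big(\sum_n|\partial_sA_{n,s}f|^2\Big)^{1/2}ds .$$
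By Khintchine's inequality the right side has $L^p$ norm at most $C\|f\|_p$. This proves Theorem \ref{main}. If $m$ is supported in $[-1,1]$, the constant obtained is at most $C(p,\beta)\|m\|_{C^3}$.\qed

\section{Some consequences}
By the usual density argument, Theorem \ref{main} extends to all $f\in L^p(\R^2)$, $1<p<\infty$, and gives $\T_tf\to m(0)f$ almost everywhere as $t\to0$. It also applies to the hyperbolic Riesz means $\mathcal R^\gamma_t$ of \cite{E,C}, whose multiplier is $(1-t^2\xi_1^2\xi_2^2)_+^\gamma$.

\begin{Theorem}\label{riesz}
Let $1<p<\infty$ and $\gamma>6\,|1/p-1/2|$. Then $f\mapsto\sup_{t>0}|\mathcal R^\gamma_tf|$ is bounded on $L^p(\R^2)$, and $\mathcal R_t^\gamma f\to f$ almost everywhere as $t\to0$. In particular this holds on $L^2(\R^2)$ for every $\gamma>0$.
\end{Theorem}

\begin{proof}
For $u\ge0$ write $(1-u^2)_+^\gamma=\sum_{l\ge0}2^{-l\gamma}m_l(u)$, where each $m_l$ is smooth and supported in $[-1,1]$, and $\|m_l\|_{C^a}\le C2^{la}$ for $0\le a\le3$. For $l\ge1$ we take $m_l$ supported in a subinterval of $[1/4,1]$ of length $O(2^{-l})$.

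By Theorem \ref{main}, the maximal operator for $m_l$ has norm $O(2^{3l})$ on every $L^q$, $1<q<\infty$. On $L^2$ its norm is $O(1)$. For $l\ge1$ this follows from
$$\sup_t|F(t)|^2\le2\int_0^\infty|F(t)|\,|tF'(t)|\,\frac{dt}t,$$
the Cauchy--Schwarz inequality and Plancherel's theorem. Interpolating with $q$ close to $1$ or $\infty$ and summing over $l$ gives the maximal inequality. Convergence follows by density.
\end{proof}

Sharp cutoffs can be treated along lacunary sequences. The step hyperbolic cross \cite{DTU} is the set
$$\Gamma_n=\bigcup_{\substack{j,k\ge0\\ j+k\le n}}\big\{\nu\in\Z^2:\lfloor2^{j-1}\rfloor\le|\nu_1|<2^j,\ \lfloor2^{k-1}\rfloor\le|\nu_2|<2^k\big\}.$$

\begin{Corollary}
In each of the following cases the maximal operator is bounded on the stated space, and the expressions converge to $f$ almost everywhere as $n\to\infty$.
\begin{enumerate}
\item[(i)] The Fourier sums $\sum_{\nu\in\Gamma_n}\widehat f(\nu)e^{2\pi i\nu\cdot x}$, for $f\in L^p(\mathbb T^2)$, $1<p<\infty$.
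\item[(ii)] The sums of the double Haar series over the Haar functions with support of area at least $2^{-n}$, for $f\in L^p([0,1]^2)$, $1<p<\infty$.
\item[(iii)] The Fourier projections to $\{|\xi_1\xi_2|\le2^n\}$, for $f\in L^2(\R^2)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
It suffices to prove the maximal inequalities. In (i) and (ii), subtract from $f$ its parts depending on one variable only. These give one-dimensional lacunary Fourier sums and martingales, for which the result is classical. The remainder has mean zero in each variable. For it, (ii) follows from Theorem \ref{mart}. The proof of Proposition \ref{blocks} applies to it on $\mathbb T^2$, with $R_j$ and $\Delta_j$ restricted to $j\ge0$, and gives (i).

For (iii) take $\beta=1$. The multipliers $1_{\{|\xi_1\xi_2|\le2^n\}}-\chi_n$ are bounded by $1$ and their supports have bounded overlap. Their square function is therefore bounded on $L^2$, and Proposition \ref{blocks} gives the result.
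\end{proof}

\begin{Remark}
We do not claim that the range of $\gamma$ in Theorem \ref{riesz} is sharp for $p\ne2$. Lemmas \ref{band} and \ref{green} use the geometry of the plane, and we prove nothing here about hyperbolic crosses in three or more variables.
\end{Remark}

\end{document}
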